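# Quadratic lower bounds for the degree of irrationality of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general complex abelian variety $A$ of dimension $g\ge2$, of any polarization type, satisfies $\operatorname{irr}(A)\ge g+1+(g-1)(g-2)/4$. We also prove that $\operatorname{irr}(A)$, and the gonality of every curve in $A$, are at least $g^2/2-O(g^{3/2})$. The previously known bounds were linear in $g$. The method gives the exact covering gonality of a very general Jacobian. Finally, we extend Martin's integral obstruction for abelian surfaces to every dimension.

## 1. Introduction

We work over $\mathbb C$. The *degree of irrationality* $\operatorname{irr}(X)$ is the least degree of a dominant rational map $X\dashrightarrow\mathbb P^{\dim X}$. The *covering gonality* $\operatorname{cov.gon}(X)$ is the least gonality of a curve through a general point of $X$. It is at most $\operatorname{irr}(X)$. For an abelian variety it equals the least gonality of any curve in it.

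### Known results

Martin [M1] proved that an abelian surface $A$ has $\operatorname{irr}(A)=4$ if $12$ is not in the image of the intersection pairing $\operatorname{Sym}^2NS(A)\to\mathbb Z$. The upper bound $4$ is due to Chen and Chen–Stapleton. Huang, Jiang and Yang [HJY] have since completed the case of surfaces: $\operatorname{irr}(A)=3$ if $A$ has a polarization of type $(1,d)$ with $d\mid 6$, and $\operatorname{irr}(A)=4$ otherwise.

In dimension $g\ge3$, every abelian variety satisfies $\operatorname{irr}(A)\ge g+1$ (Alzati–Pirola [AP]). For very general $A$, the best published bounds I know are the following.

* $\operatorname{irr}(A)\ge(3g+1)/2$, by Colombo, Martin, Naranjo and Pirola [CMNP].
* $\operatorname{cov.gon}(A)\ge\lceil 2g/3+1\rceil$, by Martin [M2], improving on Voisin [V].
* Every curve in $A$ has geometric genus at least $1+g(g-1)/2$, by Pirola [P2].

### New results

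**Theorem 1.** Let $A$ be a very general abelian variety of dimension $g\ge2$ and of any given polarization type. Then
$$\operatorname{irr}(A)\ \ge\ g+1+\frac{(g-1)(g-2)}4$$
and
$$\operatorname{irr}(A)\ \ge\ \operatorname{cov.gon}(A)\ \ge\ 2+\max_{2\le k\le g}\,(k-1)\left\lfloor\frac1k\binom{g-k+1}{2}\right\rfloor\ \ge\ \frac{g^2}2-\sqrt2\,g^{3/2}-2g .$$
In particular, every curve in $A$ has geometric genus at least $g^2-O(g^{3/2})$.

This improves [CMNP] for every $g\ge5$, and it asymptotically doubles Pirola's genus bound. The lower bounds for $\operatorname{irr}(A)$ compare as follows.

| $g$ | 5 | 6 | 7 | 8 | 10 | 20 | 100 |
|---|---|---|---|---|---|---|---|
| [CMNP] | 8 | 10 | 11 | 13 | 16 | 31 | 151 |
| Theorem 1 | 9 | 12 | 16 | 20 | 29 | 107 | 3746 |

Theorem 1 follows from a statement about families. A polarized abelian variety is *Hodge generic* if its Mumford–Tate group is $\mathrm{GSp}_{2g}$. An irreducible subvariety of the moduli space is *Hodge generic* if one of its points, and hence a very general one, is Hodge generic.

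For $e\ge1$, let $n_e(A)$ be the least $n$ for which there is a rational map $\mathbb P^e\dashrightarrow\operatorname{Sym}^nA$ with $e$-dimensional image. Taking fibres shows that $\operatorname{irr}(X)\ge n_e(A)$ for every $e$-dimensional subvariety $X\subset A$. Put
$$c_k=kg-\binom k2=\binom{g+1}2-\binom{g-k+1}2 .$$

**Theorem 2.** Let $B$ be an irreducible Hodge generic subvariety of dimension $b$ in a moduli space of polarized abelian varieties of dimension $g\ge2$. For very general $A\in B$:

(a) $n_e(A)\ge e+1+\dfrac{b-2g+1}{2}$ for all $e\ge1$;

(b) $n_1(A)\ge 2+(k-1)\left\lfloor\dfrac{b-c_k}{k}\right\rfloor$ for all $2\le k\le g$.

Part (a) is sharp for Jacobians.

**Corollary 3.** Let $g\ge2$.

(i) If the very general member of an irreducible Hodge generic subvariety $B$ contains a curve of gonality at most $n$, then $\dim B\le 2g+2n-5$. This is sharp for $2\le n\le(g+2)/2$.

(ii) Let $C$ be a very general curve of genus $g$ and gonality $n$, where $2\le n\le\lfloor(g+3)/2\rfloor$. Then $\operatorname{cov.gon}(JC)=n$. In particular, a very general Jacobian has covering gonality exactly $\lfloor (g+3)/2\rfloor$.

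Part (i) answers a question of Naranjo and Pirola [NP] for Hodge generic subvarieties. Part (ii) answers a question of Bastianelli and Picoco [BP].

The last result complements Theorem 1 in low dimensions and needs no genericity. Let $I(A)\subset\mathbb Z$ be the ideal generated by the traces of all endomorphisms of the integral Hodge structures $H^a(A,\mathbb Z)$, $1\le a\le g$, that vanish on $H^{a,0}(A)$.

**Theorem 4.** Let $A$ be any abelian variety of dimension $g\ge2$. If $(2g)!/2\notin I(A)$, then $\operatorname{irr}(A)\ge2g$. The hypothesis holds if $A$ is Hodge generic of type $(d_1,\dots,d_g)$ and $d_g/d_1$ does not divide $(2g)!/2$.

For $g=2$, the ideal $I(A)$ is the image of the intersection pairing, so this is exactly the obstruction of [M1]. I recall that Martin has considered cohomological obstructions in higher dimension (see [M3]) and has announced the bound $2g$ for most polarization types. I claim no priority for that consequence. Theorem 1 gives more than $2g$, for all types, once $g\ge7$.

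### Method

The papers [P1, V, M2, CMNP] specialize $A$ to a variety isogenous to a product with one fixed factor, and then apply Mumford's theorem on forms and zero-cycles [Mu]. We use a transcendental version of this idea: we deform $A$ while keeping the periods of $k$ holomorphic one-forms fixed.

Such deformations pass through very general points of moduli. The mixed Ax–Schanuel theorem therefore forces the integrals of these forms to vary with maximal rank. This use of Ax–Schanuel is modelled on work on the Betti map [ACZ, G1, G2]. Mumford's vanishing then forces the zero-cycles to have many points. For (b) we add an argument of Cayley–Bacharach type, in the spirit of [BP].

## 2. Quoted results

Let $\mathbb A$ be the moduli space of principally polarized abelian $g$-folds with symplectic level-$4$ structure. Let $\mathfrak A^r\to\mathbb A$ be the $r$-th fibre power of the universal family. It is a mixed Shimura variety of Kuga type, with uniformization
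$$\pi:\mathfrak H_g\times(\mathbb C^g)^r\to\mathfrak A^r .$$
Here $\mathfrak H_g$ is the Siegel half-space, and $A_\tau=\mathbb C^g/(\mathbb Z^g+\tau\mathbb Z^g)$.

We use the following consequence of Gao's mixed Ax–Schanuel theorem [G1, Theorems 1.1 and 3.5], which is proved there for all mixed Shimura varieties of Kuga type.

**Ax–Schanuel.** Let $L$ be the intersection of $\mathfrak H_g\times(\mathbb C^g)^r$ with an affine-linear subspace, and let $S\subset\mathfrak A^r$ be an irreducible closed subvariety. Let $\Phi\subset L\cap\pi^{-1}(S)$ be a connected, locally closed complex submanifold. If $G$ is the smallest weakly special subvariety containing $\pi(\Phi)$, then
$$\dim L+\dim S\ \ge\ \dim\Phi+\dim G. \tag{AS}$$

A weakly special subvariety $G$ lies over a weakly special subvariety $G_0\subset\mathbb A$. After a finite cover of $G_0$, it is the translate of an abelian subscheme by a torsion section and a constant section of the isotrivial part ([G1, §3.3], [G2, Proposition 5.3]). We need two cases.

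**(W1)** The weakly special subvarieties contained in a fibre $A^r$ are the translates of abelian subvarieties. In this case (AS) is Ax's theorem [Ax].

**(W2)** Suppose that $\dim G_0>0$ and that $G$ contains a point $(A;y_1,\dots,y_r)$ with $A$ Hodge generic and the $y_j$ linearly independent over $\mathbb Z$. Then $G=\mathfrak A^r$.

To see (W2), recall that a weakly special subvariety of $\mathbb A$ through a Hodge generic point comes from an orbit of a normal subgroup of $\mathrm{GSp}_{2g}$. Hence $G_0=\mathbb A$. Over any finite cover of $\mathbb A$, the universal family has no isotrivial part and has endomorphism ring $\mathbb Z$. So if $G$ were a proper subvariety, its points would satisfy a nontrivial relation $\sum a_jy_j=0$ with $a_j\in\mathbb Z$. This is excluded by hypothesis.

We also use the matroid partition theorem.

**Edmonds' theorem** [E]. A finite matroid can be partitioned into $h$ independent sets, some possibly empty, if and only if $|J|\le h\cdot\operatorname{rank}(J)$ for every subset $J$.

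## 3. Deformations with fixed periods

### 3.1. Spreading out

Fix $e$ and $n$. The graphs of the rational maps $\mathbb P^e\dashrightarrow\operatorname{Sym}^nA_t$ with $e$-dimensional image, for $t\in B$, form countably many algebraic families. If none of these families dominates $B$, a very general $A_t$ admits no such map. So it suffices to bound $n$ from below when one of them dominates $B$.

Replace $B$ by an open subset of a generically finite cover, and apply an isogeny. An isogeny induces finite maps on symmetric products and preserves Hodge genericity. We may thus assume the following.

* $B$ is smooth and irreducible of dimension $b$, with a morphism $B\to\mathbb A$ that has injective differential and Hodge generic image.
* For the pulled-back family $\mathcal A\to B$, there is a rational map $\psi:B\times\mathbb P^e\dashrightarrow\operatorname{Sym}^n_B\mathcal A$ over $B$ that is generically finite onto its image.

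Over a finite Galois extension $K$ of $\mathbb C(B\times\mathbb P^e)$, write $\psi=[x_1]+\dots+[x_n]$ with $x_i\in\mathcal A(K)$. The sum $\sum x_i$ is constant along $\mathbb P^e$. Replace each $x_i$ by $N(nx_i-\sum_jx_j)$ for a sufficiently divisible $N$. This preserves generic finiteness, and we obtain
$$\sum_i x_i=0,\qquad M:=\sum_i\mathbb Zx_i\ \text{ is torsion-free.}$$
Let $y_1,\dots,y_r$ be a basis of $M$. Then
$$1\le r\le n-1. \tag{1}$$

Choose a dense open set $\Omega\subset B\times\mathbb P^e$ and a finite étale Galois cover $Y\to\Omega$ with function field $K$. After shrinking $\Omega$, all the $x_i$ are morphisms on $Y$, and
$$y=(y_1,\dots,y_r):Y\to\mathfrak A^r$$
has injective differential.

Call $s\in Y$ *generic* if the abelian variety over $s$ is Hodge generic and $y_1(s),\dots,y_r(s)$ are linearly independent over $\mathbb Z$. The nongeneric points form a countable union of proper closed subvarieties of $Y$.

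### 3.2. The slice

Choose a generic point $s_0\in Y$, lying over $t_0\in B$. Identify a small analytic neighbourhood of $s_0$ with a product of balls $B^\circ\times\Delta\subset B\times\mathbb P^e$. Lift the moduli map to $\tau:B^\circ\to\mathfrak H_g$, and lift each $y_j$ to a holomorphic map $\tilde y_j:B^\circ\times\Delta\to\mathbb C^g$. By linearity, this gives a lift $\tilde x$ of every $x\in M$.

Fix $2\le k\le g$ and a surjective linear map $P:\mathbb C^g\to\mathbb C^k$. Put
$$\Lambda=\{\tau\in\mathfrak H_g:\ P\tau=P\tau(t_0)\}.$$
The symmetric matrices killed by $P$ form the space $\operatorname{Sym}^2(\ker P)$. So $\Lambda$ is affine-linear of codimension $c_k$. Let $\Sigma'$ be an irreducible component through $t_0$ of the analytic set $\tau^{-1}(\Lambda)\subset B^\circ$. Then
$$d:=\dim\Sigma'\ \ge\ b-c_k. \tag{2}$$

For $x\in M$, let $f_x$ be the restriction of $P\circ\tilde x$ to $\Sigma'\times\Delta$. For a tuple $z=(z_1,\dots,z_m)$ in $M$, put $f_z=(f_{z_1},\dots,f_{z_m})$. We abbreviate $f_{x_i}$ to $f_i$.

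The irreducible analytic space $\Sigma'\times\Delta$ contains the generic point $s_0$. Its nongeneric points therefore lie in countably many proper analytic subsets. There are only countably many tuples $z$. By Baire's theorem we can choose $s\in\Sigma'_{\rm reg}\times\Delta$, as close to $s_0$ as we like, such that:

* $s$ is generic;
* for every tuple $z$, the rank of $df_z$ and the rank of its restriction to the tangent space of $\Delta$ are maximal at $s$, and hence constant near $s$.

Let $t\in B$ be the image of $s$, and let $\Sigma$ be a small connected neighbourhood of $t$ in $\Sigma'_{\rm reg}$. Put $T=T_s(\Sigma\times\Delta)$, and let $U\subset T$ be the tangent space to $\{t\}\times\Delta$. Then $\dim T=d+e$ and $\dim U=e$.

### 3.3. Vanishing and maximal rank

**Lemma 5.** Let $\alpha$ be a constant holomorphic form of positive degree on $\mathbb C^k$. Then the form $\sum_if_i^*\alpha$ on $\Sigma\times\Delta$ is pulled back from $\Sigma$. In particular, its contraction with any vector tangent to $\Delta$ is zero.

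*Proof.* The total space $\mathcal A_\Sigma$ is the quotient of $\Sigma\times\mathbb C^g$ by the maps
$$(t',v)\mapsto(t',\,v+a+\tau(t')a'),\qquad a,a'\in\mathbb Z^g .$$
Since $P\tau$ is constant on $\Sigma$, these maps change $Pv$ by constants. Hence $P^*\alpha$ descends to a holomorphic form $\tilde\alpha$ on $\mathcal A_\Sigma$.

The form $\sum_ix_i^*\tilde\alpha$ on the preimage $Y_\Sigma$ of $\Sigma$ is Galois invariant. It therefore defines a holomorphic form $\omega$ on $\Omega\cap(\Sigma\times\mathbb P^e)$, which is the complement of a proper analytic subset. On $\Sigma\times\Delta$ we have $\omega=\sum_i f_i^*\alpha$.

The usual trace argument extends $\omega$ to $\Sigma\times\mathbb P^e$. Indeed, the $x_i$ are algebraic, so the closure of the image of $Y_\Sigma$ in $\mathbb P^e\times(\mathcal A^n)_\Sigma$ is an analytic space. It is proper and generically finite over $\Sigma\times\mathbb P^e$. Outside a subset of codimension at least two in $\Sigma\times\mathbb P^e$, its normalization is a finite cover, locally of the form $(w_1,w_2,\dots)\mapsto(w_1^\nu,w_2,\dots)$. The pullback of $\omega$ to this cover is holomorphic, so $\omega$ is holomorphic in codimension one. Hartogs' theorem gives the extension.

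Since $H^0(\mathbb P^e,\Omega^j_{\mathbb P^e})=0$ for $j>0$, every holomorphic form on $\Sigma\times\mathbb P^e$ is pulled back from $\Sigma$. ∎

**Lemma 6.** Let $z_1,\dots,z_m\in M$ be linearly independent. Then either $df_z:T\to(\mathbb C^k)^m$ is surjective, or its kernel is contained in $U$. In particular, $df_z$ is surjective if $km\le d$.

*Proof.* Let $\rho$ be the rank of $df_z$, and suppose that $\ker df_z\not\subset U$. Near $s$, the fibre $\Phi$ of $f_z$ through $s$ is a connected manifold of dimension $d+e-\rho$. Its tangent space at $s$ is $\ker df_z$, so $\tau$ is nonconstant on $\Phi$.

Embed $\Phi$ in $\mathfrak H_g\times(\mathbb C^g)^r$ by $(\tau,\tilde y)$. Its image in $\mathfrak A^r$ contains $y(s)$, and $s$ is generic. By (W2), the smallest weakly special subvariety containing this image is $\mathfrak A^r$.

Let $S$ be the Zariski closure of $y(Y)$, so that $\dim S=b+e$. Let $L$ be defined by the condition $\tau\in\Lambda$ and the equations $P\tilde z_j=f_{z_j}(s)$ for $1\le j\le m$. Here each $\tilde z_j$ is read as an integral linear combination of the $r$ vector coordinates. These combinations are independent, so $L$ has codimension $c_k+km$.

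We have $\Phi\subset L\cap\pi^{-1}(S)$, so (AS) gives
$$(\dim\mathfrak A^r-c_k-km)+(b+e)\ \ge\ (d+e-\rho)+\dim\mathfrak A^r .$$
By (2), $\rho\ge km+d-(b-c_k)\ge km$. Thus $df_z$ is surjective.

For the last assertion, note that if the kernel lies in $U$, then $\rho\ge d$. ∎

## 4. Proof of Theorem 2(a)

Take $k=2$, so that $c_2=2g-1$. Write $x_i=\sum_ja_{ij}y_j$, and define a symmetric bilinear form on $\mathbb C^r$ by
$$q(v,w)=\sum_{i=1}^n\Big(\sum_ja_{ij}v_j\Big)\Big(\sum_ja_{ij}w_j\Big).$$
The $x_i$ span $M$, so $q$ is positive definite on $\mathbb R^r$. Hence $\sigma=\det\otimes\, q$ is a symplectic form on $(\mathbb C^2)^r=\mathbb C^2\otimes\mathbb C^r$. It remains nondegenerate on $\mathbb C^2\otimes R$ for every subspace $R\subset\mathbb C^r$ defined over $\mathbb Q$.

By construction, $f_y^*\sigma=\sum_if_i^*(dv_1\wedge dv_2)$, where $v_1,v_2$ are the coordinates on $\mathbb C^2$. Lemma 5 shows that $f_y^*\sigma$ vanishes on $\{t\}\times\Delta$, and that
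$$\sigma\big(df_y(U),\,df_y(T)\big)=0. \tag{3}$$

**Lemma 7.** The map $df_y$ is injective on $U$.

*Proof.* Suppose not. Near $s$, the fibre $\Phi$ of $f_y|_{\{t\}\times\Delta}$ through $s$ is then a connected manifold of positive dimension. Put $A=\mathcal A_t$, and let $G$ be the smallest translate of an abelian subvariety of $A^r$ containing $y(\Phi)$.

Since $\operatorname{End}(A)=\mathbb Z$, the tangent space of $G$ is $\mathbb C^g\otimes R$ for a subspace $R\subset\mathbb C^r$ defined over $\mathbb Q$. Put $r'=\dim R$. Then $r'\ge1$, because $y$ has injective differential.

Let $Z$ be the Zariski closure of $\Phi$ in the fibre $Y_t$. It is irreducible, and $y(Z)\subset G$. The lift $\tilde y(\Phi)$ lies in the affine space $\tilde y(s)+(\ker P)\otimes R$, which has dimension $(g-2)r'$. Apply (AS) and (W1) to this space and the closure of $y(Z)$. We get $(g-2)r'+\dim Z\ge\dim\Phi+gr'$, that is,
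$$\dim Z\ \ge\ \dim\Phi+2r'. \tag{4}$$

On the other hand, $f_y$ maps a neighbourhood of $s$ in $Z$ into a translate of the symplectic space $\mathbb C^2\otimes R$, and the pullback of $\sigma$ is zero. So $f_y|_Z$ has rank at most $r'$ at all smooth points of $Z$ near $s$.

By upper semicontinuity of fibre dimension, the fibre of $f_y|_Z$ through $s$ has dimension at least $\dim Z-r'$ at $s$. Near $s$, this fibre is contained in $\Phi$. So $\dim\Phi\ge\dim Z-r'$, which contradicts (4). ∎

By Lemma 7, $df_y(U)\neq0$. By (3), $df_y$ is therefore not surjective on $T$. Lemma 6 shows that its kernel lies in $U$, and Lemma 7 then shows that the kernel is zero.

Thus (3) exhibits two orthogonal subspaces, of dimensions $e$ and $d+e$, in a symplectic space of dimension $2r$. Hence
$$2r\ \ge\ d+2e\ \ge\ b-c_2+2e. \tag{5}$$
Together with (1), this proves Theorem 2(a). ∎

## 5. Proof of Theorem 2(b) and the consequences

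Let $e=1$ and $m=\lfloor(b-c_k)/k\rfloor$. An abelian variety contains no rational curve, so $n\ge2$. We may therefore assume $m\ge1$. Suppose, for a contradiction, that
$$n\le(k-1)m+1. \tag{6}$$

**Step 1: reduction to a single Galois orbit.** Some $x_i$ is nonconstant in the direction of $\mathbb P^1$. Keep only its distinct Galois conjugates, and normalize them as in §3.1. By transitivity, each resulting point occurs equally often. So we may discard repetitions, and the sum remains zero.

This does not increase $n$. We may thus assume that, in §3.1, the $x_i$ are distinct and are permuted transitively by the Galois group $\Gamma$.

Inequality (5) applies to this configuration. Since $c_2\le c_k$, it gives $2r\ge km+2$. Using $k^2/4\ge k-1$ and (6), we obtain
$$\frac k2\,(r+1)\ \ge\ \frac{k^2m}4+k\ \ge\ n. \tag{7}$$

**Step 2: a partition.** We claim that $\{2,\dots,n\}$ is a disjoint union of sets $I_2,\dots,I_k$ such that, for each $j$, we have $|I_j|\le m$ and the elements $x_i-x_1$, $i\in I_j$, are linearly independent.

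Consider the vectors $\hat x_i=(x_i,1)\in M_{\mathbb Q}\oplus\mathbb Q$. They are pairwise nonproportional. Since $\sum x_i=0$, they span this $(r+1)$-dimensional space. The group $\Gamma$ acts linearly on the space and permutes them transitively.

Choose a basis $\mathcal B$ among these vectors. For any subset $J$ of them, the average of $|\gamma\mathcal B\cap J|$ over $\gamma\in\Gamma$ is $(r+1)|J|/n$. Each $\gamma\mathcal B\cap J$ is independent, so (7) gives
$$|J|\ \le\ \frac{n}{r+1}\dim\langle J\rangle\ \le\ \frac k2\dim\langle J\rangle. \tag{8}$$

Now form the multiset consisting of $k-1$ copies of $\hat x_1$ and one copy of each other $\hat x_i$. Give it the matroid structure with rank function $\min(m+1,\dim\langle J\rangle)$. Let $J$ be a nonempty submultiset, and put $\rho=\dim\langle J\rangle$.

* By (6), $|J|\le n+k-2\le(k-1)(m+1)$.
* If $\rho=1$, then $|J|\le k-1$.
* If $\rho\ge2$, then (8) gives $|J|\le k-2+k\rho/2\le(k-1)\rho$.

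By Edmonds' theorem, the multiset splits into $k-1$ linearly independent sets, each of size at most $m+1$. Each set contains exactly one copy of $\hat x_1$. Removing these copies proves the claim.

**Step 3: isolating one point.** The map $y$ has injective differential. After relabelling, we may therefore assume that $d\tilde x_1$ is nonzero on the tangent line to $\Delta$ at $s_0$. (Step 2 holds for any labelling.) Perform the construction of §3.2 with a map $P:\mathbb C^g\to\mathbb C^k$ that does not kill the image of this line, and with $s$ close to $s_0$.

There is then $u\in U$ with $v_1:=df_1(u)\ne0$. Complete $v_1$ to a basis $v_1,\dots,v_k$ of $\mathbb C^k$.

For $2\le j\le k$ we have $k|I_j|\le km\le d$. By Lemma 6 there is $\xi_j\in T$ with
$$(df_i-df_1)(\xi_j)=-v_j\qquad\text{for all }i\in I_j .$$
Put $w_j=v_j-df_1(\xi_j)$. Then $df_i(\xi_j)+w_j$ equals $v_j$ for $i=1$, and equals $0$ for $i\in I_j$. Every $i\neq1$ lies in some $I_j$, so
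$$\sum_{i=1}^n\det\big(df_i(u),\ df_i(\xi_2)+w_2,\ \dots,\ df_i(\xi_k)+w_k\big)=\det(v_1,\dots,v_k)\ne0 .$$

Expand the left side by multilinearity. The $w_j$ do not depend on $i$, so the result is a sum of terms
$$\Big(\sum_if_i^*\alpha\Big)(u,\xi_{j_1},\dots,\xi_{j_l}),\qquad 0\le l\le k-1,$$
where each $\alpha$ is a constant form of degree $l+1$ on $\mathbb C^k$. Every such term vanishes by Lemma 5. This contradiction proves Theorem 2(b). ∎

**Proof of Theorem 1.** Take $B$ to be the whole moduli space. Then $b-c_k=D_k:=\binom{g-k+1}2$. Theorem 2(a) with $e=g$ gives the first bound, and Theorem 2(b) gives the bound with the maximum over $k$.

Since $g^2/2-gk\le D_k\le g^2/2$, we have
$$2+(k-1)\lfloor D_k/k\rfloor\ \ge\ D_k-\frac{D_k}k-k\ \ge\ \frac{g^2}2-gk-\frac{g^2}{2k}-k .$$
For $g\ge3$, the choice $k=\lceil\sqrt{g/2}\,\rceil$ makes this at least $g^2/2-\sqrt2\,g^{3/2}-2g$. For $g=2$ that number is negative.

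Finally, a curve of geometric genus $\gamma$ has gonality at most $(\gamma+3)/2$. This gives the genus bound. ∎

**Proof of Corollary 3.** The inequality in (i) is Theorem 2(a) with $e=1$.

The locus of curves of genus $g$ and gonality at most $n$ is irreducible, of dimension $\min(3g-3,\,2g+2n-5)$. It contains the hyperelliptic locus, whose monodromy group has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$ [A'C]. Its Torelli image is therefore Hodge generic and of the same dimension. This proves sharpness in (i).

For a very general $C$ in this locus, Theorem 2(a) gives
$$\operatorname{cov.gon}(JC)\ \ge\ \min\big(n,\lceil (g+2)/2\rceil\big)=n .$$
The translates of $C$ in $JC$ give the opposite inequality. ∎

## 6. Proof of Theorem 4

Suppose that $\varphi:A\dashrightarrow\mathbb P^g$ is dominant of degree $n<2g$. We show that $(2g)!/2\in I(A)$.

Choose a smooth projective model $Q$ of $\mathbb P^g$ on which the fibre map $Q\to\operatorname{Sym}^nA$ is a morphism. Let $W$ be a resolution of a component of $Q\times_{\operatorname{Sym}^nA}A^n$ that dominates $Q$. It has morphisms $\rho:W\to Q$ and $x_1,\dots,x_n:W\to A$, and $\deg x_i=(\deg\rho)/n$.

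Let $R\subset H^*(W,\mathbb Q)$ be the image of $H^*(Q,\mathbb Z)$. This is a subring on which $\int:=(\deg\rho)^{-1}\int_W$ takes integer values. Since $Q$ is rational, $R\otimes\mathbb C$ contains no nonzero class of type $(l,0)$ with $l>0$.

**Two maps into $R$.** For $\alpha\in H^a(A,\mathbb Z)$ with $a\ge1$, put
$$F(\alpha)=\sum_ix_i^*\alpha .$$
This class lies in $R$. Indeed, represent $\alpha$ by a map from $A$ to an abelian topological group that is a $K(\mathbb Z,a)$. Summing values gives a map $\operatorname{Sym}^nA\to K(\mathbb Z,a)$, whose class pulls back to $F(\alpha)$.

For homogeneous integral classes $\gamma_1,\dots,\gamma_l$ of positive degree, put
$$E(\gamma_1,\dots,\gamma_l)=\sum_{i_1,\dots,i_l\text{ distinct}}x_{i_1}^*\gamma_1\cdots x_{i_l}^*\gamma_l .$$
This differs from $F(\gamma_1)E(\gamma_2,\dots,\gamma_l)$ by a signed sum of the classes $E(\gamma_2,\dots,\gamma_1\gamma_j,\dots,\gamma_l)$. By induction on $l$, it lies in $R$.

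On classes of degree one, $E$ is alternating. It therefore defines a map $E:H^l(A,\mathbb Z)=\bigwedge^lH^1(A,\mathbb Z)\to R$, with $E(1)=1$ for $l=0$. Both $F$ and $E$ preserve Hodge types, so both vanish on $H^{l,0}(A)$ for $l>0$.

**Traces.** Let $\alpha_1,\dots,\alpha_{2g}$ be an oriented basis of $H^1(A,\mathbb Z)$. Write $\alpha_J$ for the monomials in this basis, and put $\varepsilon_J=\int_A\alpha_J\alpha_{J^c}=\pm1$. Define
$$\lambda_a=\sum_{|J|=a}\varepsilon_J\int F(\alpha_J)\,E(\alpha_{J^c}).$$
Then $\lambda_{2g}=1$. Also $\lambda_1=0$, because $H^1(Q,\mathbb Q)=0$.

By Poincaré duality, there are integral Hodge endomorphisms $u_a$ of $H^a(A,\mathbb Z)$ and $u_a'$ of $H^{2g-a}(A,\mathbb Z)$ such that
$$\int F(\alpha)E(\gamma)=\int_Au_a(\alpha)\,\gamma=\int_A\alpha\,u'_a(\gamma).$$
Both have trace $\lambda_a$. For $1\le a\le g$, the map $u_a$ kills $H^{a,0}$. For $g\le a<2g$, the map $u'_a$ kills $H^{2g-a,0}$. Hence $\lambda_a\in I(A)$ for $1\le a<2g$.

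**Newton's identity.** Adjoin anticommuting variables $\theta_1,\dots,\theta_{2g}$ of degree one to $H^*(W,\mathbb Q)$. The elements $\eta_i=\sum_j(x_i^*\alpha_j)\theta_j$, for $1\le i\le n$, commute. Their power sums and elementary symmetric functions are
$$p_a=(-1)^{\binom a2}a!\sum_{|J|=a}F(\alpha_J)\theta_J,\qquad e_l=(-1)^{\binom l2}\sum_{|J|=l}E(\alpha_J)\theta_J .$$
Since $n<2g$, we have $e_{2g}=0$. Newton's identity then reads
$$\sum_{a=1}^{2g}(-1)^{a-1}p_a\,e_{2g-a}=0 .$$
Take the coefficient of $\theta_1\cdots\theta_{2g}$ and integrate. After removing a common sign, we get $\sum_{a=1}^{2g}(-1)^{a-1}a!\,\lambda_a=0$. Therefore
$$\frac{(2g)!}2=\sum_{a=2}^{2g-1}(-1)^{a-1}\frac{a!}2\,\lambda_a\ \in I(A).$$
This proves the first assertion.

**The Hodge generic case.** It remains to show that $I(A)\subset(d_g/d_1)\mathbb Z$ when $A$ is Hodge generic. Write the polarization as $\sum d_i\alpha_i\beta_i$ in an integral basis $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ of $H^1(A,\mathbb Z)$.

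Let $L_i$ be multiplication by $\alpha_i\beta_i$. Let $N_i$ be the operator that removes the factor $\alpha_i\beta_i$ from a monomial and kills the monomials without that factor. For $I\subset\{1,\dots,g\}$, write $L_I$, $N_I$ and $d_I$ for the products over $i\in I$.

The Lefschetz operator and its dual are $\sum d_iL_i$ and $\sum d_i^{-1}N_i$. For $a\le g$, the Lefschetz summands of $H^a(A,\mathbb Q)$ are absolutely irreducible, pairwise nonisomorphic representations of $\mathrm{Sp}_{2g}$. So every Hodge endomorphism of $H^a(A,\mathbb Q)$ has the form $u=\sum_{0\le j\le a/2}\mu_jC_j$, where $\mu_j\in\mathbb Q$ and
$$C_j=\frac1{(j!)^2}\Big(\sum d_iL_i\Big)^j\Big(\sum d_i^{-1}N_i\Big)^j=\sum_{|I|=|I'|=j}\frac{d_{I'}}{d_I}\,L_{I'}N_I .$$
Each $C_j$ has integer trace, since only the terms with $I=I'$ contribute to the diagonal.

Suppose that $u$ is integral and kills $H^{a,0}$. Then $\mu_0=0$, because $H^{a,0}$ is nonzero and primitive. For $j\ge1$, take $I=\{g-j+1,\dots,g\}$ and $I'=\{1,\dots,j\}$. Since $a\le g$, there is a set $J$ of size $a-2j$ disjoint from both.

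The coefficient of $L_{I'}\alpha_J$ in $u(L_I\alpha_J)$ is $\mu_jd_{I'}/d_I$, and it must be an integer. The ratio $d_I/d_{I'}$ is an integer multiple of $d_g/d_1$. Hence $d_g/d_1$ divides every $\mu_j$, and so it divides $\operatorname{tr}u$. ∎

**Remark.** Let $g=2$. A Hodge endomorphism of $H^1(A,\mathbb Z)$ that kills $H^{1,0}$ is zero. A Hodge endomorphism of $H^2(A,\mathbb Z)$ that kills $H^{2,0}$ kills the transcendental lattice and has image in $NS(A)$. By unimodularity, such endomorphisms are exactly the maps $\alpha\mapsto\sum_i(\alpha\cdot D_i)D'_i$ with $D_i,D_i'\in NS(A)$. The trace of this map is $\sum_iD_i\cdot D'_i$. So $I(A)$ is the image of the intersection pairing, and $(2g)!/2=12$, as in [M1].

## References

[A'C] N. A'Campo, *Tresses, monodromie et le groupe symplectique*, Comment. Math. Helv. 54 (1979).

[AP] A. Alzati, G. P. Pirola, *On the holomorphic length of a complex projective variety*, Arch. Math. 59 (1992), 398–402.

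[ACZ] Y. André, P. Corvaja, U. Zannier, *The Betti map associated to a section of an abelian scheme* (with an appendix by Z. Gao), arXiv:1802.03204.

[Ax] J. Ax, *Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups*, Amer. J. Math. 94 (1972).

[BP] F. Bastianelli, N. Picoco, *Covering gonality of symmetric products of curves and Cayley–Bacharach condition on Grassmannians*, arXiv:2208.00990.

[CMNP] E. Colombo, O. Martin, J. C. Naranjo, G. P. Pirola, *Degree of irrationality of a very general abelian variety*, IMRN (2022), arXiv:1906.11309.

[E] J. Edmonds, *Minimum partition of a matroid into independent subsets*, J. Res. Nat. Bur. Standards 69B (1965), 67–72.

[G1] Z. Gao, *Mixed Ax–Schanuel for the universal abelian varieties and some applications*, Compos. Math. 156 (2020), 2263–2297.

[G2] Z. Gao, *Generic rank of Betti map and unlikely intersections*, arXiv:1810.12929.

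[HJY] S. Huang, Z. Jiang, X. Yang, *Degree of irrationality of abelian surfaces*, arXiv:2609.02169.

[M1] O. Martin, *The degree of irrationality of most abelian surfaces is 4*, arXiv:1911.00296.

[M2] O. Martin, *On a conjecture of Voisin on the gonality of very general abelian varieties*, arXiv:1902.01311.

[M3] O. Martin, *Zero-cycles and measures of irrationality for abelian varieties*, Ph.D. thesis, University of Chicago, 2020.

[Mu] D. Mumford, *Rational equivalence of 0-cycles on surfaces*, J. Math. Kyoto Univ. 9 (1969), 195–204.

[NP] J. C. Naranjo, G. P. Pirola, *Hyperelliptic Jacobians and isogenies*, arXiv:1705.10154.

[P1] G. P. Pirola, *Curves on generic Kummer varieties*, Duke Math. J. 59 (1989).

[P2] G. P. Pirola, *Abel–Jacobi invariant and curves on generic abelian varieties*, in Abelian Varieties (Egloffstein, 1993), de Gruyter, 1995.

[V] C. Voisin, *Chow ring and gonality of general abelian varieties*, Ann. H. Lebesgue 1 (2018), 313–332.
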